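\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exem}[subsection]{Example}
\newtheorem*{rema*}{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\ct{\operatorname{ct}}

\begin{document}

\title{Kac-Moody groups of rank two over the integers,\\ and the finite generation of $SL_2(\Z[t,t^{-1}])$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A split Kac-Moody group over $\Q$ acts on one masure for each prime number. The elements fixing the origins of all these masures form its arithmetic subgroup. For the loop group of $SL_2$ this subgroup is $SL_2(\Z[t,t^{-1}])$. We prove that it is generated by elementary matrices, and hence by four elements. This settles a problem left open by S.~Bachmuth and H.~Mochizuki in 1982. We also prove that, in every indefinite type of rank two, the arithmetic subgroup is not finitely generated.
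\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The integral points of a simply connected Chevalley group have two descriptions \cite[\S8]{Sg}. They are the products of root elements with integer parameters, and they are the rational points which preserve the integral forms of the representations. For a Kac-Moody group the first description comes from the functor of J.~Tits \cite{Ti}. The second was given a geometric meaning by G.~Rousseau \cite{Ro}: over a valued field, preserving the integral forms means fixing the origin of the masure (see \cite{He} for a recent account of masures). In \cite[4.12]{Ro} he asks how the two descriptions compare over the valuation ring, and he treats the loop group of $SL_2$ by a theorem of H.~Chu \cite{Ch}. The complementary question, whether Tits' group over a valuation ring injects into the group over its fraction field, is studied in \cite{MM}.

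Over $\Z$ the comparison is a classical problem already for this loop group: is $SL_2(\Z[t,t^{-1}])$ generated by elementary matrices, or at least finitely generated? P.~M.~Cohn \cite{Co} showed that elementary matrices do not generate $SL_2(\Z[t])$. S.~Bachmuth and H.~Mochizuki \cite{BM} obtained the same conclusion for Laurent polynomials in two or more variables over $\Z$, but left the case of one variable undecided. It is also beyond the later negative results of P.~Abramenko \cite{Ab}. The group is known not to be finitely presented, by S.~Krsti\'c and J.~McCool \cite{KM} and by K.-U.~Bux and K.~Wortman \cite{BW}. For simply connected Chevalley groups without $SL_2$ factors, elementary generation over $\Z[t,t^{-1}]$ is known from work beginning with A.~Suslin \cite{Su} and completed by A.~Stavrova \cite{St}. To our knowledge both questions for $SL_2$ have remained open.

The purpose of this article is to answer them affirmatively: \emph{the group $SL_2(\Z[t,t^{-1}])$ is generated by four elementary matrices} (Theorem \ref{main}). We also show that this does not extend to all Kac-Moody groups: \emph{in every indefinite type of rank two, the common fixator of the origins of the $p$-adic masures is not finitely generated} (Theorem \ref{indef}). For these types the two descriptions of the integral points are therefore different.

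The first part defines the arithmetic subgroup. The second and third parts concern $SL_2(\Z[t,t^{-1}])$; they are elementary and can be read on their own. In the second part we attach a positive integer, the height, to each pair of opposite vertices in the twin tree of $SL_2(\Q[t,t^{-1}])$. Its variation is governed by two lattices in a rational plane. In the third part we show that a chain joining two pairs of height one can be lowered until it has height one throughout. The ingredients are Minkowski's theorem on linear forms, the inequality $0<1-xy<1$ for $0<x,y<1$, and a reduction modulo a prime dividing the height. In the fourth part we show that, in indefinite type, the analogous height obeys a maximum principle which forbids such a lowering.

The product of the two trees was used for this group in \cite{BW}. Lowering paths with respect to a height is the classical method of peak reduction, or of combinatorial Morse theory \cite{BB}. The factor $1-xy$ is the one familiar from the Szeg\H{o}--Baxter recursion for Toeplitz determinants \cite{Ba}.

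\section{The arithmetic subgroup}\label{s1}

We fix here the groups to be compared.

\subsection{Integral forms and masures}\label{setup}

1) Let $A=(a_{ij})$ be a Kac-Moody matrix, with a free root generating system and the convention $a_{ij}=\alpha_j(\alpha_i^\vee)$. Let $G$ be the minimal Kac-Moody group over $\Q$ \cite[1.6]{Ro}. It is generated by a torus and the root elements $x_\alpha(r)$, for $\alpha$ a real root and $r\in\Q$. Each simple root gives a homomorphism $\varphi_i:SL_2(\Q)\to G$. We write $E$ for the subgroup generated by the $x_{\pm\alpha_i}(1)$, that is, by the groups $\varphi_i(SL_2(\Z))$.

2) By the \emph{integral forms} we mean Tits' integral enveloping algebra, with the adjoint action, and the forms $L_\Z(\lambda)$ of the integrable modules of highest or lowest weight $\lambda$ \cite[2.1, 2.14]{Ro}. For a prime $p$, the group $G$ acts on the masure attached to the $p$-adic valuation of $\Q$. The fixator of the origin is the stabilizer of all the integral forms tensored with $\Z_{(p)}$ \cite[4.9, 4.12.1, 4.13.4, 5.1]{Ro}.

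The \emph{arithmetic subgroup} $\Gamma$ is the intersection of these fixators over all $p$. Thus $\Gamma$ is the stabilizer in $G$ of the integral forms. It contains $E$.

3) The loop group $SL_2(\Q[t,t^{-1}])$, of type $\widetilde A_1$, also acts on a masure for each $p$. The fixator of the origin is $SL_2(\Z_{(p)}[t,t^{-1}])$ \cite[4.12.3b and Erratum (b2)]{Ro}. Its arithmetic subgroup is therefore $SL_2(\Z[t,t^{-1}])$.

\begin{lemm}\label{comm}
For $g\in G$ and a real root $\alpha$, there is an integer $n\geq1$ such that $gx_\alpha(n)g^{-1}\in\Gamma$.
\end{lemm}

\begin{proof}
As $g$ is a finite product of generators, there is an integer $m\geq1$ such that $g$ preserves the forms over $\Z_{(p)}$ for all $p\nmid m$. The same then holds for $gx_\alpha(n)g^{-1}$, for any integer $n$. This element acts as $\exp(nX)$, where $X=\mathrm{Ad}(g)e_\alpha\in\mathfrak g_\Q$ acts locally nilpotently. Choose $n$ with $nX\in m\mathfrak g_\Z$. For $p\mid m$ we have $m^k/k!\in\Z_{(p)}$ for all $k$, so $\exp(\pm nX)$ preserves the forms over $\Z_{(p)}$ too.
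\end{proof}

\section{Frames and their heights}\label{s2}

In this part and the next we put $R=\Z[t,t^{-1}]$, $R_\Q=\Q[t,t^{-1}]$ and $M=R^2\subset M_\Q=R_\Q^2$. The determinant of two vectors is written $u\wedge v$.

\subsection{Frames}\label{frames}

1) A \emph{frame} is a $\Q$-plane $V\subset M_\Q$ spanned by a basis of the $R_\Q$-module $M_\Q$. Then $M_\Q=\bigoplus_{k\in\Z}t^kV$. The component of $u\in M_\Q$ in $V$ is its \emph{constant term} $\ct(u)$; it depends on $V$. There is an integer $n=n(V)$ with $V\wedge V=\Q t^n$. For $a,b\in V$ with $a\wedge b=rt^n$, we write $|a\wedge b|=|r|$.

2) Put $V[t]=\bigoplus_{k\geq0}t^kV$ and $V[t^{-1}]=\bigoplus_{k\leq0}t^kV$, and define
\[
L_+=M\cap V[t],\qquad L_-=M\cap V[t^{-1}],\qquad \Lambda_\pm=\ct(L_\pm)\subset V.
\]
The map $\ct$ identifies $L_+/tL_+$ with $\Lambda_+$, and $L_-/t^{-1}L_-$ with $\Lambda_-$. The \emph{height} of $V$ is
\[
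N(V)=[\,M:L_+\oplus t^{-1}L_-\,].
\]
This index is finite. Indeed the subgroup spans $M_\Q$ over $\Q$, and it contains $t^m\Z[t]^2+t^{-m}\Z[t^{-1}]^2$ for large $m$. Objects attached to a second frame $V'$ will carry a prime.

3) Replacing $V$ by $tV$ multiplies $L_\pm$ and $\Lambda_\pm$ by $t$ and preserves the height. The substitution $t\mapsto t^{-1}$ exchanges the two signs and also preserves the height. The words ``by symmetry'' refer to these two operations.

\begin{lemm}\label{free}
The module $L_+$ has a $\Z[t]$-basis which is an $R$-basis of $M$, and likewise for $L_-$ over $\Z[t^{-1}]$. Both $\Lambda_+$ and $\Lambda_-$ are lattices of covolume $1$ in $V$, that is, their bases $(a,a')$ satisfy $|a\wedge a'|=1$.
\end{lemm}

\begin{proof}
For large $m$ there is a descending chain of $\Q[t]$-modules from $t^{-m}\Q[t]^2$ to $V[t]$ whose successive quotients are isomorphic to $\Q[t]/(t)$. Suppose one term is spanned by an $R$-basis $(u,u')$ of $M$. As $SL_2(\Z)$ is transitive on $\mathbb P^1(\Q)$, we can change this basis so that the next term is spanned by $(u,tu')$, which is again a basis of $M$.

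By induction $V[t]$ is spanned over $\Q[t]$ by a basis $(u,u')$ of $M$, and then $L_+=\Z[t]u\oplus\Z[t]u'$. The unit $u\wedge u'$ of $R$ generates $t^n\Q[t]$, so it equals $\pm t^n$. Hence $\ct(u)\wedge\ct(u')=\pm t^n$. The other sign follows by symmetry.
\end{proof}

\begin{prop}\label{move}
Let $a\in\Lambda_+$ and $b\in\Lambda_-$ be primitive vectors with $\delta=|a\wedge b|\neq0$. Consider the frame $V'=\Q a\oplus\Q tb$.

a) We have $L'_+=\{u\in L_+\mid\ct(u)\in\Z a\}$ and $t^{-1}L'_-=\{u\in L_-\mid\ct(u)\in\Z b\}$.

b) The vector $tb/\delta$ is primitive in $\Lambda'_+$ and generates the image of $tL_+$ in $\Lambda'_+$. The vector $a/\delta$ is primitive in $\Lambda'_-$ and generates the image of $L_-$ in $\Lambda'_-$.

c) We have $N(V')=\delta\,N(V)$.
\end{prop}

We say that $V'$ is obtained from $V$ by the \emph{move} along $(a,b)$.

\begin{proof}
a) This follows from $V'[t]=\Q a\oplus tV[t]$ and $t^{-1}V'[t^{-1}]=\Q b\oplus t^{-1}V[t^{-1}]$.

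b) Choose a basis $(u,u')$ of $L_+$ with $\ct(u)=a$. Then $\ct(u')=\lambda a+\mu b$ with $|\mu|=1/\delta$. By a), $(u,tu')$ is a basis of $L'_+$, and $L_+=L'_++\Z u'$. The constant term of $tu'$ relative to $V'$ is $\mu tb$. This gives the first assertion, and the second follows by symmetry.

c) Put $K=L'_+\oplus t^{-1}L_-$ and $\phi(z)=t^{-n}\,a\wedge\ct(z)\in\Q$. The abelian group $M/K$ is finitely generated, and $K\otimes\Q=\ker\phi$. Hence there is a constant $C$ such that $[M:K+\Z z]=C|\phi(z)|$ for all $z\in M$ with $\phi(z)\neq0$. Choose $w\in L_-$ with $\ct(w)=b$. Then
\[
L_+\oplus t^{-1}L_-=K+\Z u',\qquad L'_+\oplus t^{-1}L'_-=K+\Z w,
\]
while $|\phi(u')|=1$ and $|\phi(w)|=\delta$.
\end{proof}

\subsection{Cusps and slides}\label{cusps}

1) A \emph{cusp} is a line of $\Q(t)^2$. The cusps of a frame $V$ are the lines $[a]=\Q(t)a$, for $a\in V\setminus\{0\}$; they correspond bijectively to the $\Q$-lines of $V$. After the move along $(a,b)$, both $[a]$ and $[b]$ are still cusps of the frame.

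2) For a cusp $\xi$ of $V$, write $\xi\cap V\cap M=\Z v$. The vector $v$ lies in both $\Lambda_+$ and $\Lambda_-$, so
\[
v=c_+v_+=c_-v_-,
\]
with $v_\pm$ primitive in $\Lambda_\pm$ and $c_\pm=c_\pm(\xi)$ positive integers. We say that $\xi$ is \emph{tight} in $V$ if $c_+=c_-=1$.

3) A \emph{positive slide} at $\xi$ is a move along $(v_+,b)$, where $(v_-,b)$ is a basis of $\Lambda_-$. It multiplies the height by $\delta=c_-/c_+$. It preserves $c_-(\xi)$, by \ref{move}b and because $v_+/\delta=v_-$.

Symmetrically, a \emph{negative slide} at $\xi$ is a move along $(a,v_-)$, where $(v_+,a)$ is a basis of $\Lambda_+$. It multiplies the height by $c_+/c_-$ and preserves $c_+(\xi)$.

\begin{lemm}\label{content}
A move along $(a,b)$ with $[a]=\xi$ replaces $c_+(\xi)$ by one of its divisors. In an infinite sequence of such moves, $c_+(\xi)$ is eventually equal to $1$. The same holds for $c_-(\xi)$ and moves with $[b]=\xi$.
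\end{lemm}

\begin{proof}
Consider the ideal $J=t^{-n}\,v\wedge L_+$ of $\Z[t]$. It is generated by the coordinates of $v$ in a basis of $L_+$. It contains a non-zero integer, since $V\cap M$ spans $V$. It is not contained in $p\Z[t]$ for any prime $p$, since $v/p\notin M$. Hence $J$ has finite index in $\Z[t]$. The values at $t=0$ of its elements form the ideal $c_+\Z$.

The move preserves $v$ and replaces $n$ by $n+1$. By \ref{move}a we have $tJ'=J\cap t\Z[t]$. So $J'\supset J$, which gives $c'_+\mid c_+$. Moreover $[\Z[t]:J]=c_+\,[\Z[t]:J']$, which gives the second assertion. The last one follows by symmetry.
\end{proof}

\begin{prop}\label{lamp}
A slide at a tight cusp $\xi$ preserves the height, and $\xi$ remains tight. If $\xi$ is tight in two frames $V$ and $W$, then a finite sequence of slides at $\xi$ leads from $V$ to $t^jW$, for some $j\in\Z$.
\end{prop}

\begin{proof}
The first assertion follows from \ref{cusps}.3 and \ref{content}. For the second we consider frames up to multiplication by powers of $t$.

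1) Take $v$ as in \ref{cusps}.2 for $V$, and choose $\sigma\in M_\Q$ with $v\wedge\sigma=1$. Every frame with cusp $\xi$ can be written
\[
V(k,g)=\Q t^kv\oplus\Q(\sigma+gv),\qquad k\in\Z,\quad g=\textstyle\sum g_it^i\in R_\Q .
\]
It does not depend on the coefficient $g_k$. We call $k$ its position.

Suppose $\xi$ is tight in $V(k,g)$, so that $t^kv$ is primitive in both lattices. Up to sign, the vectors completing $t^kv$ to a basis of $\Lambda_-$ are the $\sigma+gv$ with $g_k$ in a certain class modulo $\Z$. Thus the positive slides lead to the frames $V(k-1,g)$, where $g_k$ may be chosen freely in this class. Likewise the negative slides lead to the frames $V(k+1,g)$, where $g_k$ may be chosen freely in one class modulo $\Z$.

2) We claim that, if $\xi$ is tight in $V(k,g)$ and in $V(l,h)$, then $g_i-h_i\in\Z$ for $i<\min(k,l)$ and for $i>\max(k,l)$.

For a suitable value of $g_k$, the module $L_+$ of $V(k,g)$ contains a vector $u=P(\sigma+gv)+Qt^kv$, with $P,Q\in\Q[t]$ and $P(0)=1$. Here $P=v\wedge u$ lies in $\Z[t]$. In the same way we get $u'=P'(\sigma+hv)+Q't^lv\in M$. Then
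\[
u\wedge u'=PP'(g-h)+QP't^k-PQ't^l\in R.
\]
As $PP'$ is invertible in $\Z[[t]]$, we obtain $g-h\in\Z(\!(t)\!)+t^{\min(k,l)}\Q[[t]]$. This is the first half of the claim, and the second follows by symmetry.

3) Write $V=V(k,g)$ and $W=V(l,h)$. Choose $m>|k|,|l|$ such that $g_i=h_i=0$ for $|i|\geq m$. Slide down to position $-m$, then up to position $m$, then down to position $l$. On the way up, when leaving a position $i<l$, give the coefficient of $t^i$ the value $h_i$. This is allowed: by 2), applied to the next frame and to $W$, the available class contains $h_i$. On the final way down, do the same when leaving a position $i>l$. All other choices are arbitrary. The frame reached is $W$.
\end{proof}

\begin{coro}\label{tight}
a) A cusp $\xi$ of $V$ is tight in $V$ if and only if $V$ has minimal height among the frames with cusp $\xi$.

b) The following conditions are equivalent: (i) $N(V)=1$; (ii) $\Lambda_+$ or $\Lambda_-$ has a basis whose two cusps are tight; (iii) $V$ is spanned by an $R$-basis of $M$.
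\end{coro}

\begin{proof}
a) If $c_+\neq c_-$, one of the two kinds of slide lowers the height. If $c_+=c_->1$, perform positive slides. They preserve $c_-$, and they preserve the height as long as $c_+=c_-$. By \ref{content} we reach a frame of the same height with $c_+\neq c_-$, and the height can then be lowered. So $\xi$ is tight in the frames of minimal height. By \ref{lamp}, all frames in which $\xi$ is tight have the same height. This proves a).

b) By a), (i) implies that every cusp of $V$ is tight, hence (ii). A basis as in (ii) lies in $M$ and has determinant $\pm t^n$, hence (iii). Finally (iii) clearly implies (i).
\end{proof}

\section{Elementary generation of the loop group}\label{s3}

We now show that chains of frames can avoid any given height $N>1$. This integer $N$ is fixed in \ref{low}--\ref{link}.

\subsection{Low cusps}\label{low}

A cusp is \emph{low} if it is a cusp of some frame of height less than $N$. Let $\sim$ be the smallest equivalence relation on cusps for which any two cusps of a frame of height less than $N$ are equivalent. A cusp equivalent to a low cusp is low.

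Let $V$ have height $N$. By \ref{tight}a, a cusp of $V$ is low exactly when it is not tight. By \ref{move}c, for primitive vectors $a\in\Lambda_+$ and $b\in\Lambda_-$,
\[
|a\wedge b|<1\quad\Longrightarrow\quad[a]\sim[b].\tag{$*$}
\]
(If $a\wedge b=0$, the two cusps are equal.) The main point is the limiting case of $(*)$.

\begin{prop}\label{key}
Let $V$ have height $N$, and let $e\in\Lambda_+$ and $f\in\Lambda_-$ be primitive vectors with $|e\wedge f|=1$. If $[e]$ and $[f]$ are low, then $[e]\sim[f]$.
\end{prop}

\begin{proof}
Suppose that $(V,e,f)$ is a counterexample. We construct an infinite sequence of counterexamples, and then reach a contradiction modulo a prime factor of $N$.

1) \emph{The next counterexample.} By \ref{free} there are $x,y\in\Q$, each determined modulo $\Z$, such that
\[
\Lambda_+=\Z e\oplus\Z a,\quad a=f+xe,\qquad\qquad \Lambda_-=\Z f\oplus\Z b,\quad b=e+yf.
\]
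We always choose $|x|<1$ and $|y|<1$. Since $|a\wedge f|=|x|$ and $|e\wedge b|=|y|$, it follows from $(*)$ that $[a]\sim[f]$ and $[b]\sim[e]$. Moreover
\[
|a\wedge b|=|1-xy|.
\]
If neither $x$ nor $y$ were an integer, we could choose both in $]0,1[$. Then $(*)$ would give $[a]\sim[b]$, and so $[e]\sim[f]$. Therefore $xy=0$ and $|a\wedge b|=1$.

Let $V'$ be obtained by the move along $(a,b)$, and put $e'=tb$ and $f'=a$. By \ref{move}, $V'$ has height $N$, $e'$ is primitive in $\Lambda'_+$, and $f'$ is primitive in $\Lambda'_-$. As $[e']\sim[e]$ and $[f']\sim[f]$, the triple $(V',e',f')$ is again a counterexample. We may thus iterate indefinitely.

When $x\neq0$ there are two choices of $x$. They differ by $1$, so the two corresponding vectors $a$ form a basis of $\Lambda_+$. When $y\neq0$, the two choices of $b$ form a basis of $\Lambda_-$.

2) \emph{Whatever the choices, some step has $x\neq0$ and some step has $y\neq0$.} Suppose $x=0$ at every step. Then every move has first vector $a=f$, and this vector is primitive in both lattices. So $c_+([f])=c_-([f])$ at every step, and by \ref{content} this number is eventually $1$. Then $[f]$ is tight in a frame of height $N$, although it is low. This is impossible. The argument for $y$ is symmetric, with the cusp $[e]$.

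3) \emph{Reduction modulo $p$.} Let $p$ be a prime dividing $N$, and denote reduction modulo $p$ by a bar. For each frame of the sequence, \ref{free} shows that $\bar L_+$ and $\bar L_-$ embed in $\bar M=\F_p[t,t^{-1}]^2$. The injection $L_+\oplus t^{-1}L_-\to M$ has a cokernel of order $N$, so its reduction is not injective. Thus
\[
H=\bar L_+\cap t^{-1}\bar L_-\neq0.
\]
For two consecutive frames, both $H$ and $H'$ lie in $\bar L_+\cap\bar L_-$, by \ref{move}a. Hence
\[
H\wedge(H+H')\subset t^n\F_p[t]\cap t^{n-1}\F_p[t^{-1}]=0.
\]
So the spaces $H$ of all the frames lie on one line of $\F_p(t)^2$. This line is determined by the first frame and does not depend on our choices. Write its intersection with $\bar M$ as $\F_p[t,t^{-1}]w$.

For each frame, the line meets $\bar L_+$ in $t^r\F_p[t]w$ and $\bar L_-$ in $t^s\F_p[t^{-1}]w$, for some integers $r$ and $s$. The condition $H\neq0$ says that
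\[
r<s.
\]
Let $w_+\in\Lambda_+/p\Lambda_+$ be the class of $t^rw$, and $w_-\in\Lambda_-/p\Lambda_-$ the class of $t^sw$. Both are non-zero.

4) \emph{The contradiction.} Suppose that $w_+\notin\F_p\bar a$ at some step. By \ref{move}a we then have $r'=r+1$. Since $t^{r'}w\in t\bar L_+$, \ref{move}b shows that $w'_+$ is a non-zero multiple of $\bar e'$. But $(e',a')$ is a basis of $\Lambda'_+$ for any choice of $a'$, so $w'_+\notin\F_p\bar a'$. Thus the condition persists, and $r$ increases by $1$ at every later step.

Suppose similarly that $w_-\notin\F_p\bar b$ at some step. By \ref{move}a we have $t^{s+1}w\notin\bar L'_-$, whereas $t^sw\in\bar L_-\subset\bar L'_-$. So $s'=s$, and by \ref{move}b the class $w'_-$ is a non-zero multiple of $\bar f'$. This condition persists as well, and $s$ is constant from then on.

At the first step with $x\neq0$, the two choices of $a$ are independent modulo $p$; choose one with $w_+\notin\F_p\bar a$. At the first step with $y\neq0$, choose $b$ with $w_-\notin\F_p\bar b$. Both steps occur, by 2). Then $r$ tends to infinity while $s$ is eventually constant. This contradicts $r<s$.
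\end{proof}

\begin{prop}\label{link}
A frame $V$ of height $N$ has low cusps, and they are all equivalent.
\end{prop}

\begin{proof}
Consider the Farey graph of $\Lambda_+$. Its vertices are the cusps of $V$, and its edges are the pairs $\{[e_1],[e_2]\}$ with $(e_1,e_2)$ a basis of $\Lambda_+$. It is connected, by the Euclidean algorithm. By \ref{tight}b no edge joins two tight cusps. In particular low cusps exist.

The neighbours of $[e_1]$ are the $[e_2+ke_1]$, for $k\in\Z$, and consecutive ones are adjacent. If $[e_1]$ is tight they are all low, so a path can go around $[e_1]$. Hence the low cusps span a connected subgraph. It remains to treat a basis $(e_1,e_2)$ of $\Lambda_+$ whose two cusps are low.

The lattice $\Lambda_-$ has covolume $1$. By Minkowski's theorem on linear forms, it contains a non-zero vector $b$ with
\[
|e_1\wedge b|<1,\qquad |e_2\wedge b|\leq1,
\]
and we may take $b$ primitive. By $(*)$ we have $[b]\sim[e_1]$, so $[b]$ is low. Then $[b]\sim[e_2]$, by $(*)$ or by \ref{key}.
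\end{proof}

\begin{theo}\label{main}
The group $SL_2(\Z[t,t^{-1}])$ is equal to its subgroup $E_2(\Z[t,t^{-1}])$ generated by the elementary matrices. It is generated by the four matrices
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad
\begin{pmatrix}1&t^{-1}\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
\end{theo}

\begin{proof}
1) Call two frames adjacent if they have a common cusp. The resulting graph is connected. Indeed $R_\Q$ is Euclidean, so $GL_2(R_\Q)$ is generated by elementary and diagonal matrices, and for such a matrix $h$ the frames $g\Q^2$ and $gh\Q^2$ have a common cusp.

2) Let $N>1$. We show that two frames of height $<N$ which are joined through frames of height $\leq N$ are also joined through frames of height $<N$.

By \ref{link}, the low cusps of a frame $V$ of height $\leq N$ determine one class $\kappa(V)$ for $\sim$. Let $V$ and $W$ be two such frames with a common cusp $\xi$. If $\xi$ is low, then $\kappa(V)=\kappa(W)$. Otherwise both frames have height $N$, and $\xi$ is tight in both. By \ref{lamp} they are joined, up to a power of $t$, by slides at $\xi$ through frames of height $N$. In each slide the other cusp used is not tight, by \ref{tight}b. It is therefore a low cusp of the two consecutive frames. So again $\kappa(V)=\kappa(W)$.

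Thus $\kappa$ is constant along paths of frames of height $\leq N$. By the definition of $\sim$, two frames of height $<N$ with the same class are joined through frames of height $<N$.

3) Let $g\in SL_2(R)$. The frames $\Q^2$ and $g\Q^2$ have height $1$. By 1), 2) and descending induction on the maximal height of a path, they are joined through frames of height $1$. By \ref{tight}b these frames can be written $g_k\Q^2$, with $g_k\in GL_2(R)$, where the first matrix is $1$ and the last is $g$.

Since $g_k\Q^2$ and $g_{k+1}\Q^2$ have a common cusp, there are $\gamma,\gamma'\in SL_2(\Z)$ such that the first columns of $g_k\gamma$ and $g_{k+1}\gamma'$ both span it. Then $(g_k\gamma)^{-1}g_{k+1}\gamma'$ is an upper triangular element of $GL_2(R)$. So $g$ is a product of elementary and diagonal matrices over $R$. The diagonal matrices normalize $E_2(R)$, and those of determinant $1$ belong to it. Hence $g\in E_2(R)$.

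4) The group generated by the four matrices contains $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&t^{-1}\\-t&0\end{smallmatrix}\right)$, hence $\mathrm{diag}(t,t^{-1})$. Conjugating the four matrices by the powers of this element gives all elementary matrices with off-diagonal entry $t^k$. These generate $E_2(R)$.
\end{proof}

\begin{coro}\label{subring}
For every subring $D$ of $\Q$, we have $SL_2(D[t,t^{-1}])=E_2(D[t,t^{-1}])$. In other words, Tits' group of type $\widetilde A_1$ over $D$ maps onto the loop group over $D$.
\end{coro}

\begin{proof}
An element $g$ has its coefficients in some $\Z[1/m]\subset D$. Write it as a product of elementary matrices over $R_\Q$. The ring $\Z[1/m]$ is dense in $\prod_{p\mid m}\Q_p$. Replace the finitely many non-zero off-diagonal coefficients of the factors by close elements of $\Z[1/m]$. We obtain $g'\in E_2(\Z[1/m][t,t^{-1}])$ such that $g'^{-1}g$ is integral at every $p\mid m$. Then $g'^{-1}g\in SL_2(R)$, and \ref{main} applies.
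\end{proof}

\begin{exem}
The coordinates of $v=(2,t-1)$ generate a non-principal ideal. The maps $z\mapsto z+h\,(v\wedge z)v$, for $h\in R$, are the analogues of Cohn's non-elementary matrix. Here is a direct verification that they are elementary.

It suffices to take $h=t^j$. Put $a_k=\bigl(2(t^k-1)/(t-1),\,t^k\bigr)$, $a=a_j$ and $b=a_{j+1}$. Then $b-a=t^jv$ and $a\wedge b=-2t^j$. Let $\tau_u(z)=z+t^{-j}(u\wedge z)u$, so that our map is $\tau_{b-a}$. In the basis $(a,b)$ of $M_\Q$,
\[
\tau_a\tau_b\tau_{b-a}=\begin{pmatrix}1&-2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2&1\end{pmatrix}\begin{pmatrix}-1&-2\\2&3\end{pmatrix}=-1.
\]
The vectors $a$ and $b$ each have an invertible coordinate, so $\tau_a$ and $\tau_b$ lie in $E_2(R)$. Hence so does $\tau_{b-a}$.
\end{exem}

\subsection{Comparison with function fields}

The theorem becomes false if $\Z$ is replaced by $k[s]$, for a field $k$. Indeed $k[t,t^{-1}][s]$ is a polynomial ring over a domain which is not a field, and for such rings $SL_2\neq E_2$ \cite{Cs}. The difference appears in step 1) of the proof of \ref{key}. For the absolute value defined by the degree, $|x|<1$ and $|y|<1$ imply $|1-xy|=1$, so that move never lowers the height.

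\section{Indefinite types of rank two}\label{s4}

We return to the notation of \ref{setup}. We take the simply connected group attached to
\[
A=\begin{pmatrix}2&-m_1\\-m_2&2\end{pmatrix},\qquad m_1m_2>4,
\]
with fundamental weights $\omega_1,\omega_2$. Throughout, $\{i,j\}=\{1,2\}$; thus $2\omega_j-\alpha_j=m_i\omega_i$.

\subsection{The two trees}\label{trees}

1) Let $L_i=L_\Z(\omega_i)$, with highest weight generator $v_i$. Let $L_i^*$ be its graded dual over $\Z$, and $v_i^*$ the weight vector dual to $v_i$. The group $\Gamma$ preserves $L_i$, $L_i^*$ and their pairing. The stabilizer in $G$ of the line $\Q v_i$ is the parabolic subgroup $P_j$ generated by the positive Borel subgroup and $\varphi_j(SL_2(\Q))$. It acts on this line by a character extending $\omega_i$.

2) The two buildings of $G$ are trees $T_+$ and $T_-$. The vertices of type $i$ of $T_+$ may be identified with the lines $g\Q v_i$, and those of $T_-$ with the lines $g\Q v_i^*$. We denote the base vertices by $o_i^\pm$. The neighbours of $o_i^+$ are the lines of the plane spanned by the weight spaces $\omega_j$ and $\omega_j-\alpha_j$ of $L_j$. This plane is the standard representation of $\varphi_j(SL_2(\Q))$. The same description holds in $T_-$.

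As $SL_2(\Z)$ is transitive on $\mathbb P^1(\Q)$, the group $E$ is transitive on the edges of each tree. For a vertex $x$ of either tree, let $v_x$ be the primitive integral vector on the line $x$, defined up to sign. When $x'$ runs over the neighbours of $x$, the vectors $\pm v_{x'}$ are the primitive vectors of a lattice $\Lambda_x$ of rank two. This is clear for the base vertices, and follows in general from the transitivity of $E$.

3) The product $X=T_+\times T_-$ is a contractible square complex. A vertex $(x,y)$ is \emph{even} of type $i$ if $x$ and $y$ both have type $i$. We then put
\[
N(x,y)=|\langle v_y,v_x\rangle|\in\Z_{\geq0},\qquad h(x,y)=N(x,y)^{\sqrt{m_i}}.
\]
These functions are $\Gamma$-invariant. Each square has two even vertices, which are diagonally opposite.

The link of $(x,y)$ is the complete bipartite graph on the neighbours $x'$ of $x$ and the neighbours $y'$ of $y$. The \emph{lower link} of an even vertex $(x,y)$ is the subgraph formed by all these vertices and by the edges $\{x',y'\}$ with $h(x',y')\leq h(x,y)$.

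\begin{lemm}\label{det}
Let $(x,y)$ be even of type $i$, with $N(x,y)\neq0$. Then $(x,y)$ lies in the $G$-orbit of $(o_i^+,o_i^-)$, and the pairing $\Lambda_y\times\Lambda_x\to\Z$ has determinant $\pm N(x,y)^{m_i}$.
\end{lemm}

\begin{rema*}
This is a form of the identity between generalized minors of S.~Fomin and A.~Zelevinsky \cite[Th.~1.17]{FZ}.
\end{rema*}

\begin{proof}
Using $E$, we may assume that $y=o_i^-$ and $x=go_i^+$ with $g\in E$. Then $v_x=\pm gv_i$ and $\Lambda_x=g\Lambda_{o_i^+}$. As $\langle v_i^*,gv_i\rangle\neq0$, the Birkhoff decomposition gives $g=uq$, with $u$ in the negative unipotent group and $q\in P_j$. So $(x,y)=u(o_i^+,o_i^-)$ and $N(x,y)=|\omega_i(q)|$.

The pairing of $\Lambda_{o_i^-}$ with $\Lambda_{o_i^+}$ is perfect. The element $u^{-1}$ acts unipotently on $\Lambda_{o_i^-}\otimes\Q$, and $q$ acts on $\Lambda_{o_i^+}\otimes\Q$ with determinant $(2\omega_j-\alpha_j)(q)=\omega_i(q)^{m_i}$. The result follows.
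\end{proof}

\begin{lemm}\label{forest}
Let $\Lambda$ and $\Lambda'$ be lattices of covolume $1$ in $\R^2$, and let $0<\varepsilon\leq1/3$. Let $\mathcal F$ be the bipartite graph on the primitive vectors of $\Lambda$ and of $\Lambda'$, up to sign, in which $w\in\Lambda$ and $w'\in\Lambda'$ are joined when $|w\wedge w'|\leq\varepsilon$.

a) The graph $\mathcal F$ has no circuit.

b) Let $\Delta\subset SL_2(\R)$ be a group preserving both lattices. Suppose that every vertex is fixed by a non-trivial unipotent element of $\Delta$. Then no connected component of $\mathcal F$ is stable under $\Delta$.
\end{lemm}

\begin{proof}
Along a path $(w_k)$ without backtracking we have $|w_{k-1}\wedge w_{k+1}|\geq1$, and
\[
(w_{k-1}\wedge w_{k+1})\,w_k=(w_k\wedge w_{k+1})\,w_{k-1}+(w_{k-1}\wedge w_k)\,w_{k+1}.
\]
Hence, for every seminorm on $\R^2$,
\[
\|w_k\|\leq\varepsilon\,(\|w_{k-1}\|+\|w_{k+1}\|).\tag{$**$}
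\]
On a circuit this fails at a vector of maximal Euclidean norm. This proves a).

For b), let $w$ be a vertex of a stable component; say $w\in\Lambda$. Complete it to a basis $(w,z)$ of $\Lambda$, and let $\gamma\in\Delta$ be a non-trivial unipotent element fixing $z$. Then $\gamma w\neq\pm w$. Apply $(**)$ to the path from $w$ to $\gamma w$, with the seminorm $\|u\|=|u\wedge z|$. This seminorm equals $1$ at both ends. It is therefore at most $1$ along the path, and at most $2\varepsilon$ at the interior vertices. The vertex following $w$ is thus a primitive vector $u\in\Lambda'$ with
\[
|u\wedge w|\leq\varepsilon,\qquad|u\wedge z|\leq2\varepsilon.
\]

Let $u'$ be obtained in the same way from $z+w$. Then $|u'\wedge w|\leq\varepsilon$ and $|u'\wedge z|\leq3\varepsilon$. So $|u\wedge u'|\leq5\varepsilon^2<1$, and $u'=\pm u$. By induction $|u\wedge(z+kw)|\leq2\varepsilon$ for all $k\geq0$. Therefore $u=cw$ with $|c|\leq2\varepsilon<1$.

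Now $u$ lies in the same component. The same argument, with the two lattices exchanged, gives a primitive vector of $\Lambda$ of the form $c'u$ with $|c'|<1$. This vector must be $\pm w$, although $|cc'|<1$. This is absurd.
\end{proof}

\begin{theo}\label{indef}
If $m_1m_2>4$, the arithmetic subgroup $\Gamma$ is not finitely generated. In particular, the subgroup $E$ generated by the $x_{\pm\alpha_i}(1)$ has infinite index in $\Gamma$.
\end{theo}

\begin{proof}
1) Let $z=(x,y)$ be even of type $i$, with $N=N(z)\neq0$. Identify $\Lambda_x$ with $\Z^2$, and embed $\Lambda_y$ in $\R^2$ by the rule $\langle w',w\rangle=N^{m_i/2}\,w'\wedge w$. By \ref{det} its image has covolume $1$. The lower link of $z$ is then the graph $\mathcal F$ of \ref{forest}, with
\[
\varepsilon=N^{\sqrt{m_i/m_j}\,-\,m_i/2}.
\]
The exponent is negative, because $m_1m_2>4$. So there is $h_0\geq1$ such that $\varepsilon\leq1/3$ whenever $h(z)>h_0$.

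Write $z=g(o_i^+,o_i^-)$, and put $\Delta_z=\Gamma\cap g\varphi_j(SL_2(\Q))g^{-1}$. This group fixes $z$. It acts on $\R^2$ with determinant $1$, compatibly with the embeddings of both lattices. The vectors of both lattices have rational directions, and by \ref{comm} every rational direction is fixed by a non-trivial unipotent element of $\Delta_z$. By \ref{forest}, if $h(z)>h_0$, the lower link of $z$ has no circuit and none of its components is stable under $\Delta_z$.

2) Suppose that $\Gamma$ is finitely generated. Join $o=(o_2^+,o_2^-)$ by an edge path to its image under each generator. The $\Gamma$-translates of these paths form a connected graph $Y$ containing $\Gamma o$. On the even vertices of $Y$, the function $h$ is bounded by some $h_1\geq h_0$.

The pairing of $\Lambda_{o_2^-}$ with $\Lambda_{o_2^+}$ takes arbitrarily large values on primitive vectors. So there is a square with diagonal $\{o,z\}$ such that $h(z)>h_1$. Let $c$ be a path from $o$ to $z$ along two sides of this square. Its last edge defines a vertex $w$ of the link of $z$.

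3) Let $\gamma\in\Delta_z$, and let $c'$ be a path in $Y$ from $o$ to $\gamma o$. With coefficients in $\F_2$, the chain $\zeta=c+\gamma c+c'$ is a cycle. As $X$ is contractible, $\zeta$ is the boundary of a finite set $C$ of squares. Every even vertex of $\zeta$ other than $z$ lies in $Y$.

We claim that $h\leq h(z)$ at all even vertices of squares of $C$. Otherwise, choose such a vertex $z'$ with $h(z')$ maximal. It does not lie on $\zeta$. So the squares of $C$ at $z'$ define a finite non-empty set of edges in the lower link of $z'$, in which every vertex has even degree. This set contains a circuit, contrary to 1).

By the claim, the squares of $C$ at $z$ define a $1$-chain in the lower link of $z$. Its boundary is $w+\gamma w$. Hence $w$ and $\gamma w$ lie in the same component of the lower link. As this holds for every $\gamma\in\Delta_z$, that component is stable under $\Delta_z$. This contradicts 1).
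\end{proof}

\subsection{Remarks}

1) The question whether the stabilizer of a single form $L_\Z(\lambda)$ reduces to $E$ is considered in \cite{ACLM}. This stabilizer contains $\Gamma$, so the answer is negative for the matrices of \ref{indef}.

2) Among the indecomposable matrices of rank two and of infinite type, only the twisted affine one, $(m_1,m_2)=(1,4)$ up to order, is covered by neither \ref{main} nor \ref{indef}. We have also not treated the other case left open in \cite{BM}, that of Laurent polynomials in two variables over a field.

\bigskip
\noindent{\bf Index of notation}

\smallskip\noindent
{\bf\ref{setup}}: $G$, $x_\alpha$, $\varphi_i$, $E$, $\Gamma$.\qquad
{\bf\S\ref{s2}}: $R$, $R_\Q$, $M$, $M_\Q$.\qquad
{\bf\ref{frames}}: $\ct$, $n(V)$, $|a\wedge b|$, $L_\pm$, $\Lambda_\pm$, $N(V)$.

\noindent
{\bf\ref{cusps}}: $[a]$, $c_\pm$, $v_\pm$.\qquad
{\bf\ref{low}}: $\sim$.\qquad
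{\bf\ref{trees}}: $L_i$, $P_j$, $T_\pm$, $o_i^\pm$, $v_x$, $\Lambda_x$, $X$, $N(x,y)$, $h$.

\end{document}
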